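# Unconditional uniqueness and large-data well-posedness for planar Schrödinger maps in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Schrödinger maps from $\mathbb R^2$ to $\mathbb S^2$ are unique in $C_t\dot H^1$, with no smallness, symmetry, or auxiliary space-time assumption. More generally, finite-energy weak solutions are unique as long as their energy has no upward jump of a definite size. This lowers the regularity in Shimizu's uniqueness theorem by one derivative, to the scaling-critical level. We also prove local well-posedness for all finite-energy data.

## 1. Introduction

We study
$$
\partial_tu=u\times\Delta u=\partial_j(u\times\partial_ju),\qquad u:I\times\mathbb R^2\to\mathbb S^2. \tag{1.1}
$$
Let $\mathcal H=\{u:\mathbb R^2\to\mathbb S^2:\nabla u\in L^2\}$ and $\mathcal E(u)=\frac12\|\nabla u\|_2^2$. Convergence in $\mathcal H$ means convergence in $L^2_{\rm loc}$ together with convergence of gradients in $L^2$.

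A *weak solution* is a sphere-valued distributional solution of the divergence form of (1.1) with $\|\nabla u\|_{L^\infty L^2}\le E$ for some $E<\infty$. At frequencies below $\lambda$, the $L^2$ norm of $u_t$ is $O(E\lambda)$. At frequencies above $\lambda$, the $L^2$ norm of $u$ is $O(E/\lambda)$. Hence $u$ has a representative, which we always use, such that
$$
\|u(t)-u(s)\|_2\le CE|t-s|^{1/2}. \tag{1.2}
$$
In particular $u(t)\in\mathcal H$ for every $t$, and $\nabla u$ is weakly continuous in $L^2$.

### Previous results

Sulem, Sulem and Bardos [SSB] constructed global weak solutions. McGahagan [M] proved large-data local existence and uniqueness in $L^\infty(\dot H^1\cap\dot H^3)$. Shimizu [Sh] proved uniqueness in
$$C_tL^\infty\cap L^\infty_t(\dot H^1\cap\dot H^2).$$
To my knowledge, this was the best unconditional uniqueness theorem for general large data.

The known results at lower regularity carry other restrictions.

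- Kato and Koch [KK] proved uniqueness for the Coulomb-gauged derivative system in $H^{3/4+}$, which corresponds to maps in $H^{7/4+}$.
- Ma, Zhao and Wang [MZW] proved weak–strong uniqueness when one solution is smooth.
- For small energy, Bejenaru, Ionescu, Kenig and Tataru [BIKT] proved critical global well-posedness, with rough solutions obtained as limits of smooth ones. Li [L] treated Kähler targets.
- For smooth solutions below the harmonic-map energy, there are critical continuation criteria [Sm, DS, CH].
- On $\mathbb T^2$, Tu and Zhou [TZ] proved local well-posedness in $H^s$, $s>11/6$, with uniqueness among limits of smooth solutions.

### New results

**Theorem 1.1 (Uniqueness).** For every $E>0$ there is $\varepsilon_*(E)>0$ such that, for given initial data, there is at most one weak solution on $[0,T]$ with $\|\nabla u\|_{L^\infty L^2}\le E$ and
$$
\limsup_{s\downarrow t}\mathcal E(u(s))\le\mathcal E(u(t))+\varepsilon_*(E)\qquad\text{for all }t\in[0,T). \tag{1.3}
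$$
In particular, uniqueness holds in each of the following classes:

- (a) $C([0,T];\mathcal H)$;
- (b) $L^\infty([0,T];\dot H^1\cap\dot H^s)$, for any $s>1$;
- (c) weak solutions with nonincreasing energy;
- (d) weak solutions for which $\sup_t\mathcal E(u(t))$ is below an absolute constant.

Class (b) is contained in class (a), by interpolation with (1.2). Its case $s=2$ contains Shimizu's theorem.

**Theorem 1.2 (Well-posedness).** Let $u_0\in\mathcal H$ and $\|\nabla u_0\|_2\le E$.

1. There is a unique maximal solution $u\in C([0,T_+);\mathcal H)$ with $u(0)=u_0$, and $T_+>0$. It conserves energy, and $\nabla u\in L^3L^6\cap L^4L^4$ on compact subintervals.
2. Every weak solution $v$ with $v(0)=u_0$ and $\mathcal E(v(t))\le\mathcal E(u_0)$ for all $t$ equals $u$ wherever both are defined.
3. If $u_{0,k}\to u_0$ in $\mathcal H$ and $T<T_+$, then the corresponding solutions exist on $[0,T]$ for large $k$ and converge to $u$ in $C([0,T];\mathcal H)$.
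4. If $T_+<\infty$, the limit $u(T_+)$ given by (1.2) satisfies $\mathcal E(u(T_+))<\mathcal E(u_0)-\varepsilon_*(E)$. In particular, small-energy solutions are global.
5. If $\nabla u_0\in H^s$ with $s>0$, then $\nabla u\in C([0,T_+);H^s)$.

**Condition (1.3) cannot be omitted.** Merle, Raphaël and Rodnianski [MRR] constructed smooth finite-energy solutions on $[0,T)$ that concentrate a harmonic map as $t\uparrow T$. For such a solution, $-u(T-t)$ is a weak solution on $[0,T]$ that is not continuous in $\mathcal H$ at $t=0$. It therefore differs from the solution of Theorem 1.2 with the same data. Thus (b) fails at $s=1$.

### Method

We estimate the part of $u$ at frequency $K\lambda$, with $K$ large, in a frame along the mollification of $u$ at frequency $\lambda$. For waves travelling in the $x_1$ direction we use the gauge $A_2=0$. The connection is then bounded by the $x_2$-integral of the mollified energy density. This weight moves at speed $O(\lambda)$, while the wave moves at speed about $K\lambda$, so a virial identity controls their interaction. All other errors are cubic.

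Several ingredients are borrowed. The virial argument is a form of the bilinear identity of Planchon and Vega [PV], used for Schrödinger maps in [Sm, DS, TZ]. Combining such identities with Strichartz bounds in a bootstrap is in the spirit of Ifrim and Tataru [IT]. Frequency-dependent gauges go back to Tao [T1], and frequency-dependent time intervals appear in [KT]. The mollification estimates are modelled on [CET]. Theorem 1.1 is the analogue of theorems of Freire [F] and Rupflin [R] for the harmonic map heat flow.

## 2. Notation and the main estimate

Constants in $\lesssim$ may depend on $E$. We write $L^qL^p=L^q_tL^p_x$. The frequencies $\lambda,\mu,\kappa,N$ are dyadic and at least $1$.

Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $S_\lambda$ have symbol $\chi(\xi_1/\lambda)\chi(\xi_2/\lambda)$, and put
$$P_\mu=S_{2\mu}-S_\mu,\qquad \widetilde P_\mu=S_{8\mu}-S_{\mu/4}.$$
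Changing one factor of the symbol at a time gives $P_\mu=Q^1_\mu+Q^2_\mu$, where $Q_\mu^j$ has a smooth, real, even symbol supported in
$$\Gamma^j_\mu=\{|\xi_j|\ge\mu,\ |\xi|_\infty\le4\mu\}.$$

On a compact interval $J$, whose left endpoint we always call $t_0$, set
$$
X=L^\infty L^2\cap L^3L^6,\qquad X_0=L^3L^6\cap L^4L^4,\qquad Z=L^{3/2}L^3\cap L^2L^2,
$$
each with the maximum of the two norms. By interpolation, $X\subset X_0$.

Besides Bernstein's inequalities, we use three standard facts; see [T2] and [CK].

- **Littlewood–Paley.** If $\widehat f_\kappa$ is supported in $|\xi|\sim\kappa$ and $2\le p<\infty$, then $\|\sum f_\kappa\|_p^2\lesssim\sum\|f_\kappa\|_p^2$. Dually, $\sum_\mu\|\widetilde P_\mu f\|_{3/2}^2\lesssim\|f\|_{3/2}^2$.
- **Strichartz.** If $(\partial_t-i\Delta)\phi=f_1+f_2$, then $\|\phi\|_X\lesssim\|\phi(t_0)\|_2+\|f_1\|_{L^{3/2}L^{6/5}}+\|f_2\|_{L^1L^2}$.
- **Christ–Kiselev.** Let $\mathcal K(t,s):L^2\to L^6$ be a strongly continuous family. If $g\mapsto\int_J\mathcal K(t,s)g(s)\,ds$ is bounded from $L^2L^2$ to $L^3L^6$, then restricting the integral to $s<t$ increases the norm by at most an absolute factor.

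We say that a weak solution on a compact interval $I$ satisfies (H) if
$$
|I|\le\varepsilon,\qquad \|\nabla u(t)\|_2\le E,\qquad \|\nabla(1-S_1)u(t)\|_2+\|\nabla S_1u(t)\|_4\le\varepsilon\quad(t\in I). \tag{H}
$$
This does not require small energy. In Section 8 we obtain it by rescaling.

**Theorem 2.1.** There is $\varepsilon_0(E)>0$ with the following property. If $u$ satisfies (H) with $\varepsilon\le\varepsilon_0$, then
$$
\Big(\sum_{\lambda\ge1}\lambda^2\|(1-S_\lambda)u\|_{X(I)}^2\Big)^{1/2}+\|\nabla u\|_{X_0(I)}\lesssim\varepsilon. \tag{2.1}
$$
Moreover, $u$ conserves energy and belongs to $C(I;\mathcal H)$. If $v$ also satisfies (H) and $u(t_0)-v(t_0)\in L^2$, then
$$
\|u-v\|_{X(I)}\lesssim\|u(t_0)-v(t_0)\|_2. \tag{2.2}
$$

Sections 3–7 prove this theorem. Throughout them, $u$ satisfies (H), $\varepsilon$ is small depending on $E$, and $J\subset I$.

## 3. The mollified map

Fix $\lambda$ and put $U=S_\lambda u$. Since $u\times\partial_ju$ is weakly continuous in $L^2$, the functions $U$, $U_t$ and all their spatial derivatives are bounded and continuous. By (H) and Bernstein's inequality,
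$$\|\nabla U\|_\infty\lesssim\varepsilon\lambda,\qquad \lambda\|u-U\|_2\lesssim\varepsilon.$$
Averaging $\big||U(x)|-1\big|\le|U(x)-U(y)|+|U(y)-u(y)|$ over $|y-x|\le\lambda^{-1}$ gives $\||U|-1\|_\infty\lesssim\varepsilon$. We may therefore define $n=U/|U|$. It satisfies
$$
\begin{gathered}
|U-n|\le|U-u|,\qquad |\nabla n|\lesssim|\nabla U|,\qquad |\nabla^2n|\lesssim|\nabla^2U|+\lambda|\nabla U|,\\
|n_t|\lesssim|n\times U_t|,\qquad \|n_t\|_2+\|\nabla^2n\|_2\lesssim\lambda.
\end{gathered}\tag{3.1}
$$

Let $q\in\mathbb S^2$ be constant and put $d=u-q$. The constraint $|u|=1$ and equation (1.1) give
$$
q\cdot d=-\tfrac12|d|^2,\qquad u_t-q\times\Delta u=\partial_j(d\times\partial_jd). \tag{3.2}
$$
Since $q\times(d\times\partial_jd)=(q\cdot\partial_jd)d-(q\cdot d)\partial_jd$, the tangential part of the last expression is cubic:
$$
q\times(u_t-q\times\Delta u)=\partial_j\mathcal C_j(d),\qquad \mathcal C_j(d)=\tfrac12|d|^2\partial_jd-(d\cdot\partial_jd)d. \tag{3.3}
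$$

For a convolution operator $T$, the notation $\{T(\cdots)\}(x)$ means: apply $T$ with $q$ held constant, evaluate at $x$, and then set $q=n(x)$. Define
$$[g]_p=\lambda\|g-n\|_p+\|\nabla n\|_p.$$

**Lemma 3.1.** Suppose the kernel of $T$ is $O(\lambda^{2+\ell}\langle\lambda y\rangle^{-10})$. For $k\le2$, $p\ge1$ and $1/p=\sum_{i=0}^k1/p_i$, any product of components satisfies
$$
\Big\|\Big\{T\Big(f\prod_{i=1}^k(g_i-q)\Big)\Big\}\Big\|_p\lesssim\lambda^{\ell-k}\|f\|_{p_0}\prod_{i=1}^k[g_i]_{p_i}.
$$

*Proof.* We have
$$\|g(\cdot-y)-n\|_p\le\|g-n\|_p+|y|\|\nabla n\|_p\le\lambda^{-1}\langle\lambda y\rangle[g]_p.$$
Apply Minkowski's and Hölder's inequalities to the convolution integral. ∎

Set
$$
\mathcal R=U_t-U\times\Delta U,\qquad \delta(t)=\|\nabla U\|_6+\lambda\|u-U\|_6,\qquad \theta(t)=\|\nabla(u-U)\|_2+\lambda^{-1}\|\Delta U\|_2.
$$
Then $[u]_6\lesssim\delta$ and $\theta\lesssim1$.

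**Lemma 3.2.** We have $\|n\times\mathcal R\|_{6/5}\lesssim\lambda^{-1}\delta^2$. For $k=1,2$,
$$
\|\nabla^kU\cdot\mathcal R\|_1\lesssim\lambda^{-1}\|\nabla^kU\|_6\,\delta^2+\lambda^{k-2}\theta\delta^3\lesssim\lambda^{k-2}\delta^3. \tag{3.4}
$$

*Proof.* By (3.2), $|U|-1=-\frac12\{S_\lambda|d|^2\}$ and $n\cdot\nabla^kU=-\frac12\{\nabla^kS_\lambda|d|^2\}$. Lemma 3.1 gives
$$
\||U|-1\|_3\lesssim\lambda^{-2}\delta^2,\qquad\|n\cdot\nabla^kU\|_3\lesssim\lambda^{k-2}\delta^2. \tag{3.5}
$$

Let $\mathcal R_0=U_t-n\times\Delta U$. By (3.3), $n\times\mathcal R_0=\{\partial_jS_\lambda\mathcal C_j(d)\}$. Its $L^{6/5}$ norm is $O(\lambda^{-1}\delta^2)$, by Lemma 3.1 with $f=\nabla u\in L^2$. By (3.5), the same bound holds for
$$\mathcal R-\mathcal R_0=(1-|U|)\,n\times\Delta U.$$
This proves the first claim.

Next, $n\cdot\mathcal R=n\cdot\mathcal R_0$ and $\mathcal R_0=\{S_\lambda\partial_j(d\times\partial_jd)\}$. Write
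$$
\partial_j(d\times\partial_jd)=\partial_j\big(d\times\partial_j(u-U)\big)+\partial_j(u-U)\times\partial_jU+d\times\Delta U.
$$
Lemma 3.1 gives $\|n\cdot\mathcal R\|_{3/2}\lesssim\theta\delta$. Splitting $\nabla^kU\cdot\mathcal R$ into tangential and normal parts proves (3.4). ∎

## 4. A moving weight and an axial gauge

Let $e_1$ and $e_2=n\times e_1$ be an orthonormal frame of $n^\perp$. For $\alpha=0,1,2$, with $\partial_0=\partial_t$, put
$$
e=e_1+ie_2,\qquad A_\alpha=\partial_\alpha e_1\cdot e_2,\qquad D_\alpha=\partial_\alpha+iA_\alpha,\qquad\psi_\alpha=\partial_\alpha n\cdot e.
$$
The dot product is extended bilinearly. For $V\in\mathbb R^3$, direct computation gives
$$
\begin{gathered}
D_\alpha e=-\psi_\alpha n,\qquad (n\times V)\cdot e=iV\cdot e,\qquad |V\cdot e|=|n\times V|,\\
F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=-n\cdot(\partial_\alpha n\times\partial_\beta n).
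\end{gathered}\tag{4.1}
$$

**Lemma 4.1.** Suppose $\|\delta\|_{L^3(J)}\le1$. There are a frame on $J\times\mathbb R^2$, a function $m(t,x_1)$ with $a:=\partial_1m\ge0$, and a function $\sigma(t)\ge0$ with $\|\sigma\|_{L^1(J)}\lesssim1$, such that
$$
|m|\lesssim1,\quad a\lesssim\lambda,\quad|\partial_1^2a|\lesssim\lambda^2a,\quad a(t,x_1+y)\lesssim\langle\lambda y\rangle^2a(t,x_1), \tag{4.2}
$$
$$
|m_t|\lesssim\lambda a+\sigma, \tag{4.3}
$$
$$
A_2=0,\quad|A_1|\lesssim a,\quad|\partial_1A_1|\lesssim\lambda a,\quad|A_0|\lesssim\lambda a+\sigma. \tag{4.4}
$$

*Proof.* **The weight.** Define
$$
\rho(t,x_1)=\tfrac12\int|\nabla U|^2dx_2,\qquad\Omega(y)=\arctan(\lambda y),\qquad\omega=\Omega',\qquad m=\Omega*\rho.
$$
Then $a=\omega*\rho$. The bounds (4.2) follow from $\int\rho\lesssim1$ and the corresponding bounds for $\Omega$ and $\omega$. Also $\omega*\omega\lesssim\omega$, so $\omega*a\lesssim a$.

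Since $\nabla U=S_{2\lambda}\nabla U$, the Cauchy–Schwarz inequality gives
$$|\nabla^kU(x)|^2\lesssim\lambda^{2k}\int\langle\lambda y\rangle^{-4}|\nabla U(x-y)|^2dy.$$
Integrating in $x_2$, we obtain
$$
\int|\nabla^kU|^2dx_2\lesssim\lambda^{2k-2}a\qquad(k=1,2). \tag{4.5}
$$

The local energy identity is
$$
\partial_t\tfrac12|\nabla U|^2=\partial_j(\partial_jU\cdot U_t)-\Delta U\cdot\mathcal R. \tag{4.6}
$$
Hence
$$
m_t=\omega*\int\partial_1U\cdot(U\times\Delta U+\mathcal R)\,dx_2-\Omega*\int\Delta U\cdot\mathcal R\,dx_2.
$$
By (4.5) and (3.4), $|m_t|\lesssim\lambda a+\delta^3$.

**The frame.** By (4.1) and (3.1), $F_{01}$ does not depend on the frame and belongs to $L^1(J\times\mathbb R^2)$. Choose $y_*\in\mathbb R$ so that
$$\sigma_0(t)=\int|F_{01}(t,x_1,y_*)|\,dx_1\quad\text{satisfies}\quad\int_J\sigma_0\le1.$$
Choose a frame at $(t_0,0,y_*)$. Extend it by parallel transport, that is, by solving $\partial_\alpha e=-(\partial_\alpha n\cdot e)n$, first in $t$, then in $x_1$, and then in $x_2$. The resulting frame is smooth in $x$, and it and its spatial derivatives are $C^1$ in $t$.

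By construction, $A_2=0$ everywhere, $A_1=0$ on $\{x_2=y_*\}$, and $A_0=0$ on $\{x=(0,y_*)\}$. On $\{x_2=y_*\}$ we thus have $\partial_1A_0=F_{10}$, so $|A_0|\le\sigma_0$ there.

Now integrate $\partial_2A_\alpha=F_{2\alpha}$ from $y_*$. By (3.1),
$$
\begin{gathered}
|F_{21}|\lesssim|\nabla U|^2,\qquad|\partial_1F_{21}|\lesssim|\nabla U||\nabla^2U|+\lambda|\nabla U|^2,\\
|F_{20}|\lesssim|\nabla U||\Delta U|+|\nabla U||U\times\mathcal R|.
\end{gathered}
$$
Estimate (4.5) handles every term except the last.

Both $\nabla U$ and $U\times\mathcal R$ have Fourier support in $|\xi|_\infty\le6\lambda$. For such a function $g$, Bernstein's inequality in $x_1$ gives $\sup_{x_1}\|g(x_1,\cdot)\|_{L^p(\mathbb R)}\lesssim\lambda^{1/p}\|g\|_p$. By Lemma 3.2,
$$
\sup_{x_1}\int|\nabla U||U\times\mathcal R|\,dx_2\lesssim\lambda\|\nabla U\|_6\|U\times\mathcal R\|_{6/5}\lesssim\delta^3.
$$
The lemma follows with $\sigma=\sigma_0+\delta^3$. ∎

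## 5. The linear estimate

**Proposition 5.1.** There are a dyadic $K\ge16$ and $\eta_0\in(0,1)$, depending only on $E$, with the following property. Suppose $\|\delta\|_{L^3(J)}\le\eta_0$, and let $\mu=K\lambda$. Let $W:J\to L^2(\mathbb R^2;\mathbb R^3)$ be Lipschitz, with Fourier support in $\Gamma^j_\mu$ for a fixed $j\in\{1,2\}$. Put
$$\nu=n\cdot W,\qquad G=n\times(W_t-n\times\Delta W).$$
Then
$$
\|W\|_X\lesssim\mathcal D:=\|W(t_0)\|_2+\|G\|_{L^{3/2}L^{6/5}}+\|\nu\|_X+\lambda\|\nu\|_Z.
$$

*Proof.* Exchanging the coordinates if necessary, take $j=1$. In this proof $C$ is independent of $K$, while $C_K$ may depend on it. Set
$$\mathcal X=\|W\|_X<\infty,\qquad B^2=\mathcal D^2+\mathcal D\mathcal X+\eta_0\mathcal X^2.$$

Use the frame of Lemma 4.1 and let $\phi=W\cdot e$, so that $|W|^2=|\phi|^2+\nu^2$. Since $W$ is Lipschitz into every $H^k$, the integrations by parts below are justified. We have $D_\alpha\phi=\partial_\alpha W\cdot e-\psi_\alpha\nu$. Also, $|U|\nu=U\cdot W$ has Fourier support in $|\xi|_\infty\le5\mu$. Therefore
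$$
\|D_j\phi\|_p\le C\mu\|W\|_p,\qquad\|\nabla\nu\|_p\le C\mu\|\nu\|_p. \tag{5.1}
$$

**Step 1: the $L^2$ bound.** By (4.1), $D_0\phi-iD_jD_j\phi=f$, where
$$
f=(W_t-n\times\Delta W)\cdot e-\psi_0\nu+i\big(2\psi_j\partial_j\nu+(\Delta n\cdot e)\nu-\psi_j\,\partial_jn\cdot W\big).
$$
By (3.1) and (5.1),
$$\|f\|_{6/5}\le\|G\|_{6/5}+C\mu\|\nu\|_3+C\delta\|W\|_6.$$
Hence
$$
\|f\|_{L^{3/2}L^{6/5}}\le C_K(\mathcal D+\eta_0\mathcal X). \tag{5.2}
$$
Since $\frac d{dt}\|\phi\|_2^2=2\operatorname{Re}\int\bar\phi f$, it follows that
$$
\|W\|_{L^\infty L^2}\le C_KB. \tag{5.3}
$$

**Step 2: weighted smoothing.** Let $\mathfrak p=\operatorname{Im}(\bar\phi D_1\phi)$. The equation for $\phi$ and the relation $[D_\alpha,D_\beta]=iF_{\alpha\beta}$ give
$$
\begin{aligned}
\partial_t\mathfrak p={}&\tfrac12\partial_1\Delta|\phi|^2-2\partial_j\operatorname{Re}(\overline{D_1\phi}\,D_j\phi)+\partial_1\operatorname{Im}(\bar\phi f)\\
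&+2F_{21}\operatorname{Im}(\bar\phi D_2\phi)+F_{01}|\phi|^2+2\operatorname{Im}(\bar fD_1\phi).
\end{aligned}
$$
Therefore
$$
\begin{aligned}
\frac d{dt}\int m\mathfrak p={}&\int\Big(2a|D_1\phi|^2-\tfrac12(\partial_1^2a)|\phi|^2+m_t\mathfrak p-a\operatorname{Im}(\bar\phi f)\Big)\\
&+\int m\Big(2F_{21}\operatorname{Im}(\bar\phi D_2\phi)+F_{01}|\phi|^2+2\operatorname{Im}(\bar fD_1\phi)\Big).
\end{aligned}\tag{5.4}
$$
Integrate over $J$ and estimate the terms as follows.

- By (5.1) and (5.3), the boundary terms and $\iint\sigma|\mathfrak p|$ are at most $C_K\lambda B^2$.
- By (5.1) and (5.2), the terms containing $f$ are at most $C\mu\mathcal X\|f\|_{L^{3/2}L^{6/5}}\le C_K\lambda B^2$.
- We have $\|F_{21}\|_{3/2}\le C\delta$ and $\|F_{01}\|_{3/2}\le C\lambda\delta$. So the curvature terms are at most $C\mu\eta_0\mathcal X^2$.
- By (4.2) and (4.3), the remaining errors are pointwise at most $a|D_1\phi|^2+C\lambda^2a|\phi|^2$.

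Consequently
$$\iint a|D_1\phi|^2\le C\lambda^2\iint a|W|^2+C_K\lambda B^2.$$
Now $|\partial_1W|\le|D_1\phi|+|\partial_1\nu|+C\lambda|W|$, and
$$\iint a|\partial_1\nu|^2\le C\lambda\mu^2\|\nu\|_{L^2L^2}^2\le C_K\lambda\mathcal D^2.$$
Hence
$$
\iint a|\partial_1W|^2\le C\lambda^2\iint a|W|^2+C_K\lambda B^2. \tag{5.5}
$$

Suppose $g$ has Fourier support in $\widetilde\Gamma=\{|\xi_1|\ge\mu/2,\ |\xi|_\infty\le8\mu\}$. Then $\mu g=\mu^2k(\mu\,\cdot)*\partial_1g$ for a fixed Schwartz function $k$. By Cauchy–Schwarz and the last bound in (4.2),
$$
\mu^2\int a|g|^2\le C\int a|\partial_1g|^2. \tag{5.6}
$$
For $K$ large we may therefore absorb the first term on the right of (5.5). This gives
$$
\iint a\big(|\partial_1W|^2+\lambda^2|W|^2\big)\le C_K\lambda B^2. \tag{5.7}
$$

Let $\Pi$ be a smooth multiplier at scale $\mu$, with real symbol equal to $1$ on $\Gamma^1_\mu$ and supported in $\widetilde\Gamma$. Apply (5.4), with $A=0$, $f=0$ and the same weight $m$, to the free wave $e^{it\Delta}\Pi g$. The same absorption, using (5.6), gives
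$$
\|a^{1/2}e^{it\Delta}\Pi g\|_{L^2L^2}\le C_K\lambda^{-1/2}\|g\|_2. \tag{5.8}
$$

**Step 3: the Strichartz bound.** Since $A_2=0$,
$$
(\partial_t-i\Delta)\phi=f-2A_1\partial_1\phi-\big(iA_0+\partial_1A_1+iA_1^2\big)\phi.
$$
By (4.1), (4.2) and (4.4), $|\nabla e|\le C\lambda$. The terms after $f$ are thus bounded by
$$Ca\big(|\partial_1W|+\lambda|W|\big)+C\sigma|W|.$$
By (5.7) and (5.3), their sum can be written as $a^{1/2}g_1+g_2$ with
$$\|g_1\|_{L^2L^2}\le C_K\lambda^{1/2}B,\qquad\|g_2\|_{L^1L^2}\le C_KB.$$

The dual of (5.8), followed by the homogeneous Strichartz estimate, gives
$$
\Big\|\int_Je^{i(t-s)\Delta}\Pi\big(a^{1/2}g\big)(s)\,ds\Big\|_{L^3L^6}\le C_K\lambda^{-1/2}\|g\|_{L^2L^2}.
$$
By the Christ–Kiselev lemma, the same holds for the integral over $s<t$. Use this for $g_1$, and the Strichartz estimate for $f$ and $g_2$. We obtain $\|\Pi\phi\|_{L^3L^6}\le C_KB$.

Finally, $\phi-\Pi\phi=e\cdot\Pi W-\Pi(e\cdot W)$ is a commutator, so
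$$\|\phi-\Pi\phi\|_6\le C\mu^{-1}\|\nabla e\|_\infty\|W\|_6\le CK^{-1}\|W\|_6.$$
Together with (5.3) and $\|\nu\|_X\le\mathcal D$, this gives
$$\mathcal X\le C_KB+CK^{-1}\mathcal X.$$
Choose $K$ large and then $\eta_0$ small. It follows that $\mathcal X\lesssim\mathcal D$. ∎

From now on $K$ is fixed, and implicit constants may depend on it.

## 6. The nonlinear estimate at one frequency

Let $\mu=K\lambda$. Let $h$ be either $U=S_\lambda u$ or a second solution satisfying (H). Define
$$
z=u-h,\qquad\Phi=(z\otimes\nabla u,\ z\otimes\nabla h),
$$
$$
M_p(t)=\|\nabla U\|_p+\lambda\|u-U\|_p+\lambda\|z\|_p,\qquad\gamma_\lambda=\lambda\|(1-S_\lambda)u\|_X+\lambda\|(1-S_\lambda)h\|_X.
$$

**Proposition 6.1.** Suppose that, on $J$,
$$
\varepsilon+\|\nabla U\|_{X_0}+\lambda\|u-U\|_X+\lambda\|z\|_X\le\eta\le\eta_0. \tag{6.1}
$$
Then
$$
\|P_\mu z\|_X\lesssim\|\widetilde P_\mu z(t_0)\|_2+\eta\|\widetilde P_\mu z\|_X+\gamma_\lambda\|z\|_X+\big\|M_6\|\widetilde P_\mu\Phi\|_{3/2}\big\|_{L^{3/2}(J)}. \tag{6.2}
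$$
When $h=U$, this implies
$$
\|P_\mu u\|_X\lesssim\|\widetilde P_\mu u(t_0)\|_2+\eta\|(1-S_\lambda)u\|_X. \tag{6.3}
$$

*Proof.* Let $Q$ be $Q_\mu^1$ or $Q_\mu^2$. We apply Proposition 5.1 to $W=Qz$. With $d=u-q$ and $d'=h-q$, we have
$$
\nu=-\tfrac12\big\{Q\big((d+d')\cdot z\big)\big\},\qquad G=\big\{\partial_jQ\big(\mathcal C_j(d)-\mathcal C_j(d')\big)\big\}. \tag{6.4}
$$
If $h$ is a solution, these follow by subtracting (3.2) and (3.3) for $u$ and $h$. If $h=U$, they follow from (3.2) and (3.3) for $u$ alone. Indeed, $Q$ annihilates $U$, $|U-q|^2$ and $\mathcal C_j(U-q)$, whose Fourier supports lie in $|\xi|_\infty\le6\lambda$.

Write $\mathcal C_j(d)=\mathcal T(d,d,\partial_jd)$ with $\mathcal T$ trilinear. Since $d-d'=z$,
$$
\begin{aligned}
\mathcal C_j(d)-\mathcal C_j(d')={}&\mathcal T(z,d,\partial_ju)+\mathcal T(d',z,\partial_ju)\\
&-\mathcal T(\partial_jh,d',z)-\mathcal T(d',\partial_jh,z)+\partial_j\mathcal T(d',d',z).
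\end{aligned}
$$
Componentwise, $G$ is therefore a finite linear combination of terms
$$\{\partial_jQ((g-q)\Phi)\}\quad\text{with }g\in\{u,h\},\qquad\text{and}\qquad\{\Delta Q(d'd'z)\}.$$

Split each factor $g-q$ into its low part $S_\lambda g-q$ and its high part $(1-S_\lambda)g$. Put
$$H_p(t)=\lambda\|(1-S_\lambda)u\|_p+\lambda\|(1-S_\lambda)h\|_p.$$
Since $S_\lambda h=U-S_\lambda z$, we have
$$
[g]_p+[S_\lambda g]_p\lesssim M_p,\qquad[S_\lambda g]_\infty\lesssim\lambda(\varepsilon+\lambda\|z\|_2)\lesssim\lambda\eta.
$$

If all the split factors in a term are low, their product has Fourier support in $|\xi|_\infty\le4\lambda\le\mu/4$. In that term we may replace $\Phi$ by $\widetilde P_\mu\Phi$, or $z$ by $\widetilde P_\mu z$. Every other term contains a high factor. Lemma 3.1 gives
$$
\|G\|_{6/5}\lesssim M_6\|\widetilde P_\mu\Phi\|_{3/2}+H_6\|\Phi\|_{3/2}+M_6^2\|\widetilde P_\mu z\|_2+M_6H_6\|z\|_2.
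$$
The same splitting in the formula for $\nu$ gives
$$
\begin{aligned}
\lambda\|\nu\|_{p/2}&\lesssim M_p\|\widetilde P_\mu z\|_p+H_p\|z\|_p&&(p=4,6),\\
\|\nu\|_p&\lesssim\eta\|\widetilde P_\mu z\|_p+H_2\|z\|_p&&(p=2,6).
\end{aligned}
$$
For the very last term, which contains no $q$, we used Bernstein's inequality in the form $\|Q(f_1f_2)\|_p\lesssim\mu\|f_1\|_2\|f_2\|_p$.

Now take norms in time, using
$$
\|M_6\|_{L^3}+\|M_4\|_{L^4}\lesssim\eta,\qquad\|H_6\|_{L^3}+\|H_4\|_{L^4}+\|H_2\|_{L^\infty}\lesssim\gamma_\lambda,\qquad\|\Phi\|_{3/2}\lesssim\|z\|_6.
$$
This bounds $\mathcal D$ by the right side of (6.2), and so proves (6.2).

If $h=U$, then $\gamma_\lambda\lesssim\eta$, $P_\mu z=P_\mu u$ and $\widetilde P_\mu z=\widetilde P_\mu u$. Each of the last three terms in (6.2) is $O(\eta\|z\|_X)$, which gives (6.3). ∎

## 7. Proof of Theorem 2.1

### 7.1. Space-time bounds

We do not know in advance that the left side of (2.1) is finite. We therefore start on frequency-dependent time intervals and repeatedly double their length. Define
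$$
c_\lambda(J)=\lambda\|(1-S_\lambda)u\|_{X(J)},\qquad
b(r)=\sup_{N\ge1}\ \sup_{\substack{J\subset I\\|J|\le rN^{-2}}}\Big(\sum_{\lambda\le N}c_\lambda(J)^2\Big)^{1/2}.
$$
Bisecting intervals shows that $b(2r)\le2b(r)$.

**Short intervals.** Suppose $|J|\le\varepsilon^2N^{-2}$. By (H) and Sobolev's inequality,
$$\lambda\|(1-S_\lambda)u\|_{L^3L^6}\lesssim\varepsilon\lambda^{2/3}|J|^{1/3}\le\varepsilon(\lambda/N)^{2/3}.$$
By (1.2),
$$\lambda\|(1-S_\lambda)u\|_{L^\infty L^2}\le\lambda\|(1-S_\lambda)u(t_0)\|_2+C\varepsilon\lambda/N.$$
By Plancherel's theorem and (H), $\sum_\lambda\lambda^2\|(1-S_\lambda)u(t_0)\|_2^2\lesssim\varepsilon^2$. Hence
$$
b(\varepsilon^2)\lesssim\varepsilon. \tag{7.1}
$$

**Improvement.** We claim that there are $\eta_1,C_1>0$, depending only on $E$, such that
$$
\varepsilon+b(r)\le\eta_1\quad\Longrightarrow\quad b(r)\le C_1\varepsilon. \tag{7.2}
$$

Fix $N$ and $J$ with $|J|\le rN^{-2}$, and let $\lambda\le N$. We have
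$$S_\lambda u=S_1u+\sum_{\kappa<\lambda}P_\kappa u,\qquad\|\nabla P_\kappa u\|_X\lesssim c_\kappa+c_{2\kappa}.$$
The Littlewood–Paley inequality, Minkowski's inequality and (H) give
$$
\|\nabla S_\lambda u\|_{X_0(J)}\lesssim\varepsilon+b(r). \tag{7.3}
$$
Thus, if $\eta_1$ is small, (6.1) holds for $h=U$ with $\eta=C(\varepsilon+b(r))$.

Multiply (6.3) by $\mu=K\lambda$ and square-sum over $\lambda\le N$. The initial terms contribute $O(\varepsilon)$ by (H). The finitely many frequencies $\kappa<K$ contribute $O(\varepsilon)$ by (H) and Bernstein's inequality. So
$$
\Big(\sum_{\kappa\le KN}\kappa^2\|P_\kappa u\|_{X(J)}^2\Big)^{1/2}\lesssim\varepsilon+(\varepsilon+b(r))\,b(r). \tag{7.4}
$$

For the higher frequencies, divide $J$ into $(2K)^2$ intervals of length at most $r(2KN)^{-2}$. The definition of $b(r)$ applies on each of them at frequency $2KN$. Since the time exponents in $X$ are $3$ and $\infty$,
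$$\|(1-S_{2KN})u\|_{X(J)}\le(2K)^{2/3}(2KN)^{-1}b(r).$$
Consequently, for $\lambda\le N$,
$$
c_\lambda(J)\le\sum_{\lambda\le\kappa\le KN}\frac\lambda\kappa\,\kappa\|P_\kappa u\|_{X(J)}+(2K)^{-1/3}\frac\lambda N\,b(r).
$$
The last term has $\ell^2$ norm at most $\frac2{\sqrt3}\,32^{-1/3}b(r)\le\frac12b(r)$. Young's inequality for sequences and (7.4) now give
$$b(r)\le C\varepsilon+C(\varepsilon+b(r))\,b(r)+\tfrac12b(r).$$
This proves (7.2).

For small $\varepsilon$, (7.1), (7.2) and $b(2r)\le2b(r)$ imply by induction that $b(2^k\varepsilon^2)\le C_1\varepsilon$ for all $k\ge0$. For each $N$ we may therefore take $J=I$. Letting $N\to\infty$, and $\lambda\to\infty$ in (7.3), proves (2.1).

### 7.2. Conservation of energy

By (4.6) and (3.4),
$$
\Big|\frac d{dt}\,\tfrac12\|\nabla S_\lambda u\|_2^2\Big|\lesssim\lambda^{-1}\|\Delta S_\lambda u\|_6\,\delta^2+\theta\delta^3.
$$
Since $\delta\lesssim\|\nabla u\|_6$, the right side is at most $C\|\nabla u(t)\|_6^3$, which is integrable by (2.1). As $\lambda\to\infty$, both $\theta(t)$ and $\lambda^{-1}\|\Delta S_\lambda u(t)\|_6$ tend to zero for almost every $t$.

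By dominated convergence, $\mathcal E(u(t))$ is constant. Weak continuity of $\nabla u$ then gives $u\in C(I;\mathcal H)$.

### 7.3. The difference estimate

Let $w=u-v$, take $J=I$, and set
$$Y^2=\|S_Kw\|_X^2+\sum_{\lambda\ge1}\|P_{K\lambda}w\|_X^2.$$
By (1.2), $w\in L^\infty L^2$. By (2.1), $\|P_{K\lambda}w\|_X\lesssim\varepsilon/\lambda$. So $Y<\infty$, and we may assume $Y>0$. The Littlewood–Paley inequality gives
$$\|w\|_X^2+\sum_\lambda\|\widetilde P_{K\lambda}w\|_X^2\lesssim Y^2.$$
We estimate three frequency ranges.

**Low frequencies.** Subtracting the equations gives
$$w_t=\Delta(v\times w)+\partial_j\big(w\times\partial_j(u+v)\big).$$
By Bernstein's inequality, $\|\partial_tS_Kw\|_2\lesssim\|w\|_2$. Since $|I|\le\varepsilon$,
$$\|S_Kw\|_X\lesssim\|w(t_0)\|_2+\varepsilon Y.$$

**Frequencies with $\lambda Y>\sqrt\varepsilon$.** The bound $\|P_{K\lambda}w\|_X\lesssim\varepsilon/\lambda$ shows that their $\ell^2$ sum is $O(\sqrt\varepsilon\,Y)$.

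**Frequencies with $\lambda Y\le\sqrt\varepsilon$.** By (2.1), condition (6.1) holds with $h=v$ and $\eta=C\sqrt\varepsilon$. Also $\sum_\lambda\gamma_\lambda^2\lesssim\varepsilon^2$. So the first three terms of (6.2) have $\ell^2$ sum $O(\|w(t_0)\|_2+\sqrt\varepsilon\,Y)$.

For the fourth term, note that $\Phi$ does not depend on $\lambda$. In this range,
$$M_6\lesssim\overline M(t):=\|\nabla u\|_6+\sqrt\varepsilon\,Y^{-1}\|w\|_6,\qquad\|\overline M\|_{L^3}\lesssim\sqrt\varepsilon.$$
By Minkowski's inequality (as $3/2\le2$) and the dual Littlewood–Paley inequality, the $\ell^2$ sum of the fourth term is at most a constant times
$$
\Big\|\overline M\Big(\sum_\lambda\|\widetilde P_{K\lambda}\Phi\|_{3/2}^2\Big)^{1/2}\Big\|_{L^{3/2}}\lesssim\|\overline M\|_{L^3}\|\Phi\|_{L^3L^{3/2}}\lesssim\sqrt\varepsilon\,Y.
$$

Altogether, $Y\le C\|w(t_0)\|_2+C\sqrt\varepsilon\,Y$. For small $\varepsilon$ this proves (2.2), and completes the proof of Theorem 2.1. ∎

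## 8. Proofs of the main theorems

Define the seminorms
$$\tau_\Lambda(g)=\|\nabla(1-S_\Lambda)g\|_2+\Lambda^{-1/2}\|\nabla S_\Lambda g\|_4.$$
By Bernstein's inequality, $\tau_\Lambda(g)\le C_0\|\nabla g\|_2$ with $C_0$ absolute. By density, $\tau_\Lambda(g)\to0$ as $\Lambda\to\infty$ whenever $\nabla g\in L^2$.

Call a weak solution on a compact interval $I$, with $\|\nabla u\|_{L^\infty L^2}\le E$, *tight* if
$$\limsup_{\Lambda\to\infty}\ \sup_{t\in I}\tau_\Lambda(u(t))<\varepsilon_0(E).$$
If $u$ is tight and $\Lambda$ is large, then $u(t/\Lambda^2,x/\Lambda)$ satisfies (H) on every subinterval of length at most $\varepsilon_0$. Applying Theorem 2.1 finitely many times gives the following facts.

- A tight solution lies in $C(I;\mathcal H)$, conserves energy, and has $\nabla u\in X_0(I)$.
- Two tight solutions with the same initial value coincide.

Conversely, if $u\in C(I;\mathcal H)$, then $\sup_t\tau_\Lambda(u(t))\to0$ by compactness, so $u$ is tight.

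### Proof of Theorem 1.1

Choose $\varepsilon_*$ with $2C_0\sqrt{\varepsilon_*}<\varepsilon_0$. By weak continuity,
$$
\|\nabla u(s)-\nabla u(t)\|_2^2=2\mathcal E(u(s))-2\mathcal E(u(t))+o(1)\qquad(s\to t). \tag{8.1}
$$
If (1.3) holds at a time $t$, then
$$\tau_\Lambda(u(s))\le\tau_\Lambda(u(t))+2C_0\sqrt{\varepsilon_*}$$
for all $\Lambda$ and all $s$ in some interval $[t,t']$ with $t'>t$. So $u$ is tight on $[t,t']$.

Let $u,v$ be two solutions as in the theorem, and let $t_*=\sup\{t:u=v\text{ on }[0,t]\}$. By (1.2), $u(t_*)=v(t_*)$. If $t_*<T$, both solutions are tight on an interval to the right of $t_*$, and so coincide there. This contradicts the definition of $t_*$. ∎

### Weak solutions with the energy inequality

The next lemma goes back to [SSB]. We include a proof of the form we need.

**Lemma 8.1.** For every $u_0\in\mathcal H$ there is a weak solution $v$ on $[0,\infty)$ with $v(0)=u_0$ and $\mathcal E(v(t))\le\mathcal E(u_0)$ for all $t$.

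*Proof.* For $r>0$, solve
$$\partial_tu_r=u_r\times\Delta v_r,\qquad v_r=(1-r\Delta)^{-1}u_r,\qquad u_r(0)=u_0.$$
The operator $\Delta(1-r\Delta)^{-1}$ is bounded on $L^2$ and $L^\infty$, and maps $u_0$ into $L^2\cap L^\infty$. So this is a locally Lipschitz ODE in $u_0+(L^2\cap L^\infty)$. It preserves $|u_r|=1$, and hence is globally solvable by Gronwall's inequality. Also $|v_r|\le1$, because the kernel of $(1-r\Delta)^{-1}$ is a probability density.

Since $u_r=v_r-r\Delta v_r$, we have $\partial_tu_r=\partial_j(v_r\times\partial_jv_r)$. Pairing the equation with $\Delta v_r$ shows that $\|\nabla v_r\|_2^2+r\|\Delta v_r\|_2^2$ is constant. Its initial value is at most $\|\nabla u_0\|_2^2$. It follows that
$$\|u_r-v_r\|_2\le\sqrt r\,\|\nabla u_0\|_2,$$
and that $v_r$ satisfies (1.2) uniformly in $r$.

By the Rellich and Arzelà–Ascoli theorems, along a sequence $r\to0$ the maps $v_r$ converge in $C([0,T];L^2_{\rm loc})$ for every $T$. The gradients converge weakly at each time. The limit is sphere-valued, solves (1.1) with data $u_0$, and satisfies the energy inequality. ∎

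### Proof of Theorem 1.2

**(1)** The solution of Lemma 8.1 satisfies (1.3) at $t=0$, so it is tight on some interval $[0,T]$. This gives local existence in $C([0,T];\mathcal H)$. Theorem 1.1 and concatenation give a unique maximal solution. It is tight on compact subintervals, which yields energy conservation and the space-time bounds.

**(2)** Suppose $u=v$ on $[0,t_*]$ and both are defined beyond $t_*$. Then
$$\mathcal E(v(s))\le\mathcal E(u_0)=\mathcal E(u(t_*))=\mathcal E(v(t_*)).$$
So $v$ satisfies (1.3) at $t_*$. As in the proof of Theorem 1.1, the solutions agree beyond $t_*$. Together with (1.2), this proves the claim.

**(3)** Enlarge $E$ so that it bounds every $\|\nabla u_{0,k}\|_2$. Let $v_k$ be given by Lemma 8.1 with data $u_{0,k}$. As in that lemma, the sequence is precompact in $C([0,T];L^2_{\rm loc})$. Every limit point is a weak solution with data $u_0$ and energy at most $\mathcal E(u_0)$. By (2), it equals $u$.

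If $t_k\to t$ in $[0,T]$, then $\nabla v_k(t_k)\rightharpoonup\nabla u(t)$, and
$$\limsup_k\mathcal E(v_k(t_k))\le\mathcal E(u_0)=\mathcal E(u(t)).$$
The convergence is therefore strong, and the same holds along any subsequence. Hence
$$\sup_{t\le T}\|\nabla v_k(t)-\nabla u(t)\|_2\to0.$$
Since $\tau_\Lambda(v_k)\le\tau_\Lambda(u)+C_0\|\nabla(v_k-u)\|_2$, the solution $v_k$ is tight on $[0,T]$ for large $k$. It is then the solution from (1) with data $u_{0,k}$.

**(4)** By (1.2), $u$ extends to a weak solution on $[0,T_+]$. Suppose $\mathcal E(u(T_+))\ge\mathcal E(u_0)-\varepsilon_*$. Then (8.1), with $t=T_+$, shows that $u$ is tight on an interval ending at $T_+$. So $u$ is continuous in $\mathcal H$ up to $T_+$, and by (1) it extends further. This contradicts maximality.

**(5)** On a compact subinterval of $[0,T_+)$, rescaling and subdivision give (H) with $\varepsilon$ as small as we wish. It suffices to treat one of the resulting intervals, assuming $\nabla u(t_0)\in H^s$. For $L\ge1$, put
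$$\zeta_\kappa=\kappa\min(\kappa,L)^s,\qquad\Sigma_L^2=\sum_\kappa\zeta_\kappa^2\|P_\kappa u\|_X^2.$$
By (2.1), $\Sigma_L<\infty$, and (6.3) holds for every $\lambda$ with $\eta=C\varepsilon$. Moreover,
$$\zeta_{K\lambda}\|(1-S_\lambda)u\|_X\le K^{1+s}\sum_{\kappa\ge\lambda}\frac\lambda\kappa\,\zeta_\kappa\|P_\kappa u\|_X.$$
Square-summing (6.3) gives
$$\Sigma_L\le C_s\big(1+\|\nabla u(t_0)\|_{H^s}\big)+C_s\varepsilon\Sigma_L,$$
with $C_s$ independent of $L$. Take $C_s\varepsilon\le\frac12$ and let $L\to\infty$. The dyadic series for $\nabla u$ then converges in $C_tH^s$. ∎
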